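\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exmpl}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\btot}{\beta_{\mathrm{tot}}}

\begin{document}

\title[Total bar length and Baumslag--Solitar relations]{Total bar length and Baumslag--Solitar relations in the Hamiltonian group of $\mathbb{CP}^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Hamiltonian diffeomorphism of $\CP^n$ that is symplectically conjugate to one of its proper powers has finite order. We deduce that the groups $BS(1,l)$, $|l|\ge 2$, do not embed in $\Ham(\CP^n)$, and that $\SL_d(\Z[1/s])$ for $d,s\ge 2$ acts by Hamiltonian diffeomorphisms only through a finite quotient, however large $n$ is. We show that the total length of the finite bars in the Floer barcode of a smooth Hamiltonian diffeomorphism of $\CP^n$ is finite and varies continuously. This extends Shelukhin's Smith-type inequality to maps with arbitrary fixed sets. We combine it with a congruence for spectral invariants and a calculation of the pair-of-pants product.
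\end{abstract}

\maketitle

\section{Introduction}

We write $N=n+1$, and scale the Fubini--Study form $\omega$ on $\CP^n$ so that a line has area $2N$. Hamiltonians are smooth and $1$-periodic in time, and diffeomorphisms are smooth. Floer homology has coefficients in $\mathbb{F}_p$, for a prime $p$ that is arbitrary until Section \ref{sec:main}.

In this paper we study which discrete groups act on $\CP^n$ by Hamiltonian diffeomorphisms. Polterovich \cite{polterovich} proved that the Hamiltonian group of a closed symplectic manifold with $\pi_2=0$ contains no non-uniform irreducible lattice of higher rank, and no Baumslag--Solitar group
$$BS(k,l)=\langle a,b \mid ba^kb^{-1}=a^l\rangle, \qquad |k|\neq |l|.$$
In contrast with the theorems on Zimmer's conjecture, such as \cite{bfh}, he needs no upper bound on the dimension of the manifold. His proof uses the linear growth of a difference of actions under iteration. On $\CP^n$ such a difference is only defined modulo the area of a line, and the spectral norm is bounded \cite{ep}, so this source of growth is lost. For $\CP^1$ there is a replacement from surface dynamics: Franks and Handel \cite{frankshandel} showed that a distorted area-preserving diffeomorphism with at least three fixed points is the identity. To our knowledge, for $n\ge 2$ it was not known whether $BS(1,2)$ embeds in $\Ham(\CP^n)$. We answer this for all of the groups $BS(1,l)$.

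\begin{thm}\label{thm:main}
Let $\phi\in\Ham(\CP^n)$. Suppose that $\psi\phi\psi^{-1}=\phi^l$ for a symplectomorphism $\psi$ and an integer $l$ with $|l|\ge 2$. Then $\phi$ has finite order, and its order divides $N\cdot N!\cdot(l^{2\cdot N!}-1)$.
\end{thm}

\begin{corollary}\label{cor:main}
For every $n\ge 1$:
\begin{enumerate}
\item no homomorphism $BS(1,l)\to\Ham(\CP^n)$ with $|l|\ge 2$ is injective;
\item every homomorphism $\SL_d(\Z[1/s])\to\Ham(\CP^n)$ with $d,s\ge 2$ has finite image.
\end{enumerate}
\end{corollary}

Part (2) is a statement about non-uniform higher rank lattices in products of real and $p$-adic groups. We do not obtain the corresponding statement for real lattices such as $\SL_3(\Z)$, nor for groups such as $BS(2,3)$; see Remark \ref{rmk:limits}.

Section \ref{sec:prelim} collects the results that we quote. The deepest is Shelukhin's inequality \cite{shelukhin} for the total length $\btot$ of the finite bars of the Floer barcode, which comes from the $\Z/p$-equivariant pair-of-pants product of Seidel \cite{seidel} and Shelukhin--Zhao \cite{shelukhinzhao}. It says that $\btot$ grows by a factor of at least $p$ on passing from $\phi$ to $\phi^p$, provided that $\phi^p$ has finitely many fixed points. If $\phi$ is conjugate to $\phi^p$, this suggests that $\btot(\phi)$ is either zero or infinite. We have no control on the fixed set, so in Section \ref{sec:finite} we remove that hypothesis and exclude the second alternative.

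\begin{thm}\label{thm:finite}
The function $H\mapsto\btot(\phi_H)$ on $C^\infty(S^1\times\CP^n)$ is finite and continuous. For every $\phi\in\Ham(\CP^n)$,
$$p\cdot\btot(\phi)\le\btot(\phi^p).$$
\end{thm}

The proof counts bars by polynomial approximation. For barcodes of functions this technique, which goes back to Yomdin, was developed in \cite{bpppss}.

In Section \ref{sec:congruence} we use Dold's congruences \cite{dold}, keeping track of actions, to show that the spectral invariants are almost linear under iteration modulo $2N$ when $\btot$ is small. This produces an iterate of $\phi$ with very small spectral norm. For pseudo-rotations of $\CP^n$, which have exactly $N$ periodic points, the existence of such iterates is due to Ginzburg and G\"urel \cite{ggpseudo}. Maps with no finite bars and non-isolated fixed points were studied by Atallah and Shelukhin \cite{atallah}. In Section \ref{sec:small} we show that a small spectral invariant is exactly linear under iteration, when action and mean index agree on all orbits. In Section \ref{sec:main} we compare this with conjugation invariance to prove Theorem \ref{thm:main}.

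We finish in Section \ref{sec:applications} with a version of Corollary \ref{cor:main} for general isotropic groups over number fields, and with examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{Action and mean index}\label{subsec:action}

We use the conventions of \cite[Section 3]{shelukhin}. A Hamiltonian $H$ has time-one map $\phi_H$. We set
$$H^m(t,x)=mH(mt,x),\qquad \overline H(t,x)=-H(-t,x),$$
so that $H^m$ generates $\phi_H^m$ and $\overline H$ generates $\phi_H^{-1}$. We call $H$ \emph{strongly nondegenerate} if every $H^m$ is nondegenerate. Such Hamiltonians are $C^\infty$-dense \cite{robinson}.

A capped $1$-periodic orbit $\bar x=(x,u)$ has action $\A(\bar x)=\int H(t,x(t))\,dt-\int u^*\omega$ and mean index $\Delta(\bar x)$. If it is nondegenerate it also has a Conley--Zehnder index $\mu(\bar x)$, normalised to be $n$ at the maximum of a small Morse function. Attaching a line to the capping lowers each of $\A$, $\Delta$ and $\mu$ by $2N$. Both $\A$ and $\Delta$ are multiplied by $m$ when $\bar x$ is replaced by its iterate $\bar x^m$.

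For a nondegenerate orbit, let $e^{2\pi i\theta_1},\dots,e^{2\pi i\theta_r}$ be the eigenvalues of the first kind of $D\phi_H$ on the unit circle, listed with multiplicity, where $0<\theta_s<1$. Then $r\le n$, and
\begin{equation}\label{eq:index}
\mu(\bar x)=\Delta(\bar x)+\sum_{s=1}^r(1-2\theta_s),\qquad (-1)^{\mu(\bar x)-n}=\operatorname{sign}\det(1-D\phi_H).
\end{equation}
For a nondegenerate iterate $\bar x^m$ the angles are the fractional parts of the $m\theta_s$. See \cite{long,salamonzehnder}. In particular $|\mu-\Delta|\le n$.

The difference $\A-\Delta$ is the augmented action of Ginzburg and G\"urel \cite{ggaction}. It does not depend on the capping, and it is a continuous function of the pair consisting of $H$ and a fixed point of $\phi_H$.

\begin{defn}
A Hamiltonian $H$ is \emph{diagonal} if $\A=\Delta$ on all capped $1$-periodic orbits of $H^m$, for every $m\ge1$.
\end{defn}

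Suppose that $H$ is diagonal, and fix $m$ and $\epsilon>0$. By continuity and the compactness of $\CP^n$, every $K$ sufficiently $C^\infty$-close to $H$ satisfies
\begin{equation}\label{eq:neardiagonal}
|\A-\Delta|<\epsilon\quad\text{on all capped $1$-periodic orbits of }K^m.
\end{equation}

\subsection{Spectral invariants}\label{subsec:spectral}

For nondegenerate $H$, the Floer complex $CF_*(H)$ is generated by the capped orbits and graded by $\mu$. It is finite dimensional in each degree. The action $\A(\xi)$ of a nonzero homogeneous chain $\xi$ is the largest action of an orbit appearing in it.

The homology has dimension one in each degree $n+2j$, for $j\in\Z$, and vanishes in the other degrees. Let $c_j(H)$ be the least action of a cycle representing a generator in degree $n+2j$. The $c_j$ are continuous for the $C^0$-norm, and so extend to all Hamiltonians. They satisfy $c_{j+N}=c_j+2N$, and $c_0$ is the spectral invariant of the fundamental class. We need the following properties.
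\begin{enumerate}[(S1)]
\item Duality \cite{ep}: $c_j(\overline H)=-c_{-n-j}(H)$.
\item Nondegeneracy of the spectral norm (\cite{oh}, see also \cite[Section 3]{shelukhin}): if $c_0(H)+c_0(\overline H)=0$ then $\phi_H=\mathrm{id}$.
\item Symplectic invariance: $c_j(H\circ\psi^{-1})=c_j(H)$ for every symplectomorphism $\psi$. Moreover $\psi$ identifies the capped orbits of these two Hamiltonians, preserving $\A$ and $\Delta$.
\item The action of loops \cite{seidelloops,ep}: if $\phi_H=\phi_K$, then there is a pair $(a,b)\in\R\times\Z$ such that $c_{j+b}(K)=c_j(H)+a$ for all $j$, and such that at each fixed point the values of $(\A,\Delta)$ on its cappings for $K$ are those for $H$ translated by $(a,2b)$.
\end{enumerate}
The pair in (S4) may be changed by multiples of $(2N,N)$, and up to this ambiguity it is determined by any one fixed point. As $\A$ and $\Delta$ are homogeneous, the pair for $H^m$ and $K^m$ is therefore $(ma,mb)$.

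Let $\T=\R/2N\Z$. We record the spectral invariants in a measure of mass $N$ on $\T$,
$$\sigma(H)=\sum_{j=0}^{N-1}\delta_{c_j(H)}.$$
We write $m_*$ for the pushforward of measures by multiplication by $m$ on $\T$.

\subsection{Bar lengths and the Smith-type inequality}\label{subsec:bars}

Barcodes were introduced into Floer theory by Polterovich and Shelukhin \cite{polterovichshelukhin}. We use the normal form of Usher and Zhang \cite{usherzhang}. For nondegenerate $H$, the complex $CF_*(H)$ has a homogeneous basis that is orthogonal for $\A$ and is permuted freely by recapping. It consists of one cycle of action $c_j(H)$ in each degree $n+2j$, together with pairs $(\xi,\partial\xi)$. In each degree, the actions of the basis elements are those of the capped orbits, with the same multiplicities.

The intervals $[\A(\partial\xi),\A(\xi)]$ are the \emph{finite bars}, and we take one from each orbit of the recapping action. Their lengths, in decreasing order and followed by zeros, form a sequence $\beta_1\ge\beta_2\ge\cdots$. We need the following facts from \cite{usher,usherzhang}.
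\begin{enumerate}[(B1)]
\item The $\beta_j$ depend only on $\phi=\phi_H$. They are unchanged by inversion of $\phi$ and by conjugation by symplectomorphisms.
\item $|\beta_j(\phi)-\beta_j(\phi')|\le 2\,d(\phi,\phi')$, where $d$ is Hofer's bi-invariant metric.
\item Every nonzero boundary $\eta$ has a primitive of action at most $\A(\eta)+\beta_1$.
\end{enumerate}
By (B2) the $\beta_j$ extend to all of $\Ham(\CP^n)$, where (B1) and (B2) continue to hold. We define
$$\btot(\phi)=\sum_{j\ge1}\beta_j(\phi)\in[0,\infty],$$
and abbreviate $\beta_j(\phi_H)$ and $\btot(\phi_H)$ to $\beta_j(H)$ and $\btot(H)$.

\begin{thm}[Shelukhin \cite{shelukhin}]\label{thm:shelukhin}
If $\phi^p$ has finitely many fixed points, then $p\cdot\btot(\phi)\le\btot(\phi^p)$.
\end{thm}

Here it is essential that the exponent $p$ is the characteristic of the coefficients. We only apply the theorem when $\phi^p$ is nondegenerate.

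\subsection{The pair-of-pants product}\label{subsec:pants}

The following description of the leading terms of the product is due to Seidel \cite{seidel} for squares, and to \c{C}ineli, Ginzburg and G\"urel \cite{cgg} in general.

\begin{lemma}\label{lemma:pants}
Let $K$ be strongly nondegenerate and $j\ge1$. The pair-of-pants product is induced by a chain map
$$*:CF_*(K^j)\otimes CF_*(K)\to CF_*(K^{j+1})$$
of degree $-n$ with the following properties, where $\bar y$ and $\bar x$ are capped orbits of $K^j$ and $K$.
\begin{enumerate}
\item Every term of $\bar y*\bar x$ has action at most $\A(\bar y)+\A(\bar x)$. The inequality is strict unless $y=x^j$.
\item If $\mu(\bar x^j)+\mu(\bar x)-n=\mu(\bar x^{j+1})$, then $\bar x^j*\bar x=\pm\bar x^{j+1}+(\text{terms of lower action})$.
\end{enumerate}
\end{lemma}

We recall the reason. Pull back $K\,dt$ to the pair-of-pants by a branched covering of the cylinder. The energy of a solution is then the drop in action, and a solution of zero energy covers a single $1$-periodic orbit of $K$. The linearised operator at such a solution is injective, so the solution is regular when its index is zero. The action spectra are discrete, so these conclusions survive the small perturbation needed for transversality elsewhere.

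On homology $*$ is the quantum product. In particular, the product of two cycles representing the fundamental class again represents the fundamental class.

\subsection{Generating functions}\label{subsec:gf}

We use the homogeneous generating functions of Givental \cite{givental} and Th\'eret \cite{theret}, but only as a chart near the identity.

For $f\in C^\infty(\CP^n)$, let $F(w)=|w|^2f([w])$ on $\C^N\setminus 0$. There is a $\rho>0$ such that, when $\|f\|_{C^2}\le 2\rho$, the two maps
$$z^\pm_f(w)=w\pm\tfrac{i}{2}\nabla F(w)$$
are uniformly bi-Lipschitz diffeomorphisms of $\C^N\setminus0$. The composite $z^+_f\circ(z^-_f)^{-1}$ is symplectic, commutes with $\C^*$ and preserves the norm. It descends to a Hamiltonian diffeomorphism $\Phi_f$ of $\CP^n$.

Along the segment from $f$ to $g$, the velocity of the corresponding path of diffeomorphisms is bounded by a constant times $\|f-g\|_{C^1}$. So is the oscillation of its Hamiltonian, and hence
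\begin{equation}\label{eq:hofer}
d(\Phi_f,\Phi_g)\le C\|f-g\|_{C^1}.
\end{equation}

Conversely, a Hamiltonian isotopy of $\CP^n$ lifts to a $\C^*$-equivariant Hamiltonian isotopy of $\C^N\setminus0$. Over a sufficiently short time interval, the lift has the form above with $\|f\|_{C^2}<\rho$. The function $f$ depends continuously on the Hamiltonian, for the $C^\infty$-topologies.

\section{Finiteness of the total bar length}\label{sec:finite}

\begin{lemma}\label{lemma:decay}
Every Hamiltonian $H$ has a $C^\infty$-neighbourhood $\mathcal U$, with a constant $C$, such that $\beta_j(K)\le Cj^{-2}$ for all $K\in\mathcal U$ and $j\ge1$.
\end{lemma}

\begin{proof}
Subdivide the time interval. By Section \ref{subsec:gf}, there are an integer $\nu$ and a neighbourhood $\mathcal U$ of $H$ such that each $K\in\mathcal U$ has
$$\phi_K=\Phi_{f_\nu}\circ\dots\circ\Phi_{f_1},\qquad\|f_s\|_{C^2}<\rho.$$
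Put $\kappa=(2N+1)\nu+2$. Shrink $\mathcal U$ so that the $f_s$ are uniformly bounded in $C^{2\kappa+2}$. Below, $C$ denotes various constants that are independent of $K\in\mathcal U$ and of the degree $D$.

Embed $\CP^n$ in the Hermitian matrices by $[w]\mapsto ww^*/|w|^2$, and extend the $f_s$ to compactly supported functions using a fixed tubular neighbourhood. Jackson's theorem, in the form of \cite{bbl}, approximates a compactly supported $C^r$ function on a ball by a polynomial of degree at most $D$, with $C^2$-error at most a constant times $D^{2-r}$ times its $C^r$-norm. So there are real polynomials $P_s$ of degree at most $D$ with
$$\|f_s-P_s\|_{C^2(\CP^n)}\le CD^{-2\kappa}.$$
For $D$ greater than some $D_0$, independent of $K$, we have $\|P_s\|_{C^2}\le2\rho$. Then $\phi'=\Phi_{P_\nu}\circ\dots\circ\Phi_{P_1}$ is defined.

The map $(U,x)\mapsto(x,U\phi'(x))$ is a submersion from $U(N)\times\CP^n$ to $\CP^n\times\CP^n$. By Sard's theorem, $U\phi'$ is nondegenerate for unitary matrices $U$ arbitrarily close to the identity. By \eqref{eq:hofer} and the bi-invariance of $d$, we may choose such a $U$ with
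\begin{equation}\label{eq:close}
d(\phi_K,U\phi')\le CD^{-2\kappa}.
\end{equation}

We now count the fixed points of $U\phi'$. Consider the following system, in the unknowns $w_1,\dots,w_\nu\in\C^N$, $y_1,\dots,y_\nu\in\R$ and $\zeta\in\C$:
$$\begin{cases}
y_s|w_s|^2=1, & 1\le s\le\nu,\\
z^-_{P_{s+1}}(w_{s+1})=z^+_{P_s}(w_s), & 1\le s<\nu,\\
Uz^+_{P_\nu}(w_\nu)=\zeta\, z^-_{P_1}(w_1).
\end{cases}$$
Its solution set maps continuously onto the fixed set of $U\phi'$, by sending a solution to $[z^-_{P_1}(w_1)]$. After substituting $y_s$ for $|w_s|^{-2}$, it is a system of real polynomial equations of degree at most $CD$ in $\kappa$ real variables. Milnor \cite{milnor} showed that a subset of $\R^\kappa$ defined by equations of degree at most $e$ has at most $e(2e-1)^{\kappa-1}$ components. The fixed set of $U\phi'$ is discrete, so it has at most $CD^\kappa$ points.

It follows that $\beta_j(U\phi')=0$ for $j>CD^\kappa$. By (B2) and \eqref{eq:close},
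$$\beta_j(K)\le CD^{-2\kappa}\quad\text{whenever }D>D_0\text{ and }j>CD^\kappa.$$
For large $j$, take the largest permitted $D$ to obtain $\beta_j(K)\le Cj^{-2}$. The finitely many remaining $\beta_j$ are bounded on $\mathcal U$ by (B2) and \eqref{eq:hofer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Each $\beta_j$ is continuous by (B2), and $\sum_j\beta_j$ converges locally uniformly by Lemma \ref{lemma:decay}. Hence $\btot$ is finite and continuous. By Theorem \ref{thm:shelukhin}, the inequality $p\cdot\btot(H)\le\btot(H^p)$ holds on the dense set of strongly nondegenerate Hamiltonians. Both sides are continuous in $H$, so it holds for every $H$.
\end{proof}

\section{A congruence for spectral invariants}\label{sec:congruence}

We now compare $\sigma(K^{mq})$ with $q_*\sigma(K^m)$, for a prime $q$. The argument uses only Euler characteristics, so $q$ need not be the characteristic $p$.

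\begin{lemma}\label{lemma:dold}
Let $K$ be strongly nondegenerate, let $q$ be a prime, and let $q^v$ be the largest power of $q$ dividing $m$. There is a set $E\subset\T$ of Lebesgue measure at most $\btot(K^{mq})+q\,\btot(K^m)$ such that
$$\sigma(K^{mq})(I)\equiv\big(q_*\sigma(K^m)\big)(I)\pmod{q^{v+1}}$$
for every arc $I\subset\T$ whose endpoints are not in $E$.
\end{lemma}

\begin{proof}
Write $\phi=\phi_K$. For a fixed point $x$ of $\phi^r$, let $\A_r(x)\in\T$ be its action for $K^r$ modulo $2N$, and let $\varepsilon_r(x)=\operatorname{sign}\det(1-D\phi^r(x))$. Define a signed measure
$$e_r=\sum_{\phi^r(x)=x}\varepsilon_r(x)\,\delta_{\A_r(x)}.$$
We claim that all masses of $e_{mq}-q_*e_m$ are divisible by $q^{v+1}$.

Consider a periodic orbit of $\phi$ whose minimal period $h$ divides $mq$. Its $h$ points all have the same sign and the same action. If $h\nmid m$, then the orbit contributes only to $e_{mq}$. It contributes a multiple of $h$, and $q^{v+1}$ divides $h$. If $h\mid m$, then $\A_{mq}(x)=q\A_m(x)$, and the orbit contributes
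$$h\,\big(\varepsilon_{mq}(x)-\varepsilon_m(x)\big)\,\delta_{q\A_m(x)}.$$
The sign $\varepsilon_r(x)$ is determined by the number of real eigenvalues of $D\phi^r(x)$ that exceed $1$, modulo two. It therefore depends only on the parity of $r/h$. So the contribution vanishes unless $q=2$ and $m/h$ is odd. In that case $2^v$ divides $h$ and the difference of the signs is even. This proves the claim.

By the normal form of Section \ref{subsec:bars} and the sign rule in \eqref{eq:index},
$$e_r=\sigma(K^r)+\sum_{[a,b]}\pm(\delta_b-\delta_a),$$
where $[a,b]$ runs over the finite bars of $K^r$. Let $E$ be the union of the images in $\T$ of the finite bars of $K^{mq}$, and of the intervals $[qa,qb]$ for the finite bars $[a,b]$ of $K^m$. Its measure satisfies the stated bound. If the endpoints of $I$ avoid $E$, then each of these intervals has both of its ends in $I$ or neither. So the finite bars contribute nothing to $(e_{mq}-q_*e_m)(I)$, and the lemma follows from the claim.
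\end{proof}

\begin{lemma}\label{lemma:linear}
Let $G_1,G_2,\dots$ be Hamiltonians such that $\btot(G_i^m)\to0$ as $i\to\infty$, for each $m\ge1$. After passing to a subsequence, $\sigma(G_i^m)$ converges for each $m$ to a sum $\sigma_m$ of $N$ Dirac masses, and
$$\sigma_{r\cdot N!}=r_*\sigma_{N!}\quad\text{for all }r\ge1.$$
\end{lemma}

\begin{proof}
The subsequence exists by compactness of $\T^N$ and a diagonal argument. By Theorem \ref{thm:finite} and the continuity of the $c_j$, we may choose strongly nondegenerate $K_i$ so close to $G_i$ that, for all $m\le i$ and all $j$,
$$|\btot(K_i^m)-\btot(G_i^m)|<1/i,\qquad|c_j(K_i^m)-c_j(G_i^m)|<1/i.$$
Then $\btot(K_i^m)\to0$ and $\sigma(K_i^m)\to\sigma_m$ for each $m$.

Let $m$ be a multiple of $N!$, let $q$ be a prime, and let $v$ be as in Lemma \ref{lemma:dold}. Since $q^{v+1}$ does not divide $N!$, we have $q^{v+1}>N$.

Fix $t\in\T$. Choose a small $\eta>0$ such that neither $\sigma_{mq}$ nor $q_*\sigma_m$ has an atom in $[t-3\eta,t+3\eta]\setminus\{t\}$. For large $i$, the set $E$ that Lemma \ref{lemma:dold} associates to $K_i$ has measure less than $\eta$. So there is an arc $I$ containing $t$, with one endpoint in $(t-2\eta,t-\eta)\setminus E$ and the other in $(t+\eta,t+2\eta)\setminus E$. For large $i$, the two masses of $I$ in Lemma \ref{lemma:dold} equal the masses of $\{t\}$ for $\sigma_{mq}$ and $q_*\sigma_m$. These two integers are thus congruent modulo $q^{v+1}$. They lie in $[0,N]$, so they are equal.

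Hence $\sigma_{mq}=q_*\sigma_m$. The lemma follows by induction on the number of prime factors of $r$.
\end{proof}

\section{Small spectral invariants and the pair-of-pants}\label{sec:small}

\begin{lemma}\label{lemma:small}
Let $G$ be a diagonal Hamiltonian and let $l\ge2$.
\begin{enumerate}
\item $0\le c_0(G)\le2n$.
\item If $l\,c_0(G)<1/4$ and $\beta_1(G^l)<1/4$, then $c_0(G^l)=l\,c_0(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $0<\epsilon<1/(4l)$. Let $K$ be strongly nondegenerate, and so close to $G$ that \eqref{eq:neardiagonal} holds for $m=1$ and $m=l$. Put $c=c_0(K)$, and choose a cycle of action $c$ representing the fundamental class:
$$\alpha=\sum_{\bar x\in X}a_{\bar x}\,\bar x+(\text{terms of lower action}).$$
Here $X$ is a nonempty set of capped orbits of index $n$ and action $c$, and each $a_{\bar x}$ is nonzero. The elements of $X$ have distinct underlying orbits, since the action determines the capping.

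Each $\bar x\in X$ has $0\le\Delta(\bar x)\le2n$ by \eqref{eq:index}. So $-\epsilon<c<2n+\epsilon$. Letting $K\to G$ and $\epsilon\to0$ proves (1).

For (2), we may also assume that $lc<1/4$ and $\beta_1(K^l)<1/4$. Let $\bar x\in X$. Then $\Delta(\bar x)<c+\epsilon<1/(2l)$, and \eqref{eq:index} gives
$$\sum_{s=1}^r(1-2\theta_s)=n-\Delta(\bar x)>n-1.$$
Each term on the left is less than $1$. Hence $r=n$ and $2\sum_s\theta_s=\Delta(\bar x)$, so that $l\theta_s<1$ for every $s$. Applying \eqref{eq:index} to the iterates,
$$\mu(\bar x^j)=j\Delta(\bar x)+\sum_{s=1}^n(1-2j\theta_s)=n\qquad\text{for }1\le j\le l.$$
Define $\alpha_1=\alpha$ and $\alpha_{j+1}=\alpha_j*\alpha$. By Lemma \ref{lemma:pants} and induction,
$$\alpha_l=\sum_{\bar x\in X}\pm a_{\bar x}^{\,l}\,\bar x^l+(\text{terms of lower action}).$$
This cycle represents the fundamental class, and its action is exactly $lc$. In particular $c_0(K^l)\le lc$.

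Suppose that $c_0(K^l)<lc$. Then $\alpha_l$ is homologous to a cycle $\alpha'$ of smaller action, and $\alpha_l-\alpha'$ is a nonzero boundary of action $lc$. By (B3) it has a primitive, of degree $n+1$, whose action is at most $lc+\beta_1(K^l)<1/2$. However, every capped orbit of $K^l$ of index $n+1$ has $\Delta\ge1$, and so has action greater than $1-\epsilon>1/2$. This is a contradiction.

Therefore $c_0(K^l)=l\,c_0(K)$, and (2) follows on letting $K\to G$.
\end{proof}

\section{Diffeomorphisms that are conjugate to a power}\label{sec:main}

The relation $\psi\phi\psi^{-1}=\phi^l$ need not lift to the universal cover of $\Ham(\CP^n)$. We first remove the effect of this on actions and indices.

\begin{lemma}\label{lemma:normalise}
Suppose that $\psi\phi\psi^{-1}=\phi^l$ with $l\ge2$. Then $\phi^N$ is generated by a diagonal Hamiltonian $H$ such that, for all $m\ge1$ and $j\in\Z$,
\begin{equation}\label{eq:invariance}
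c_j(H^{ml})=c_j(H^m),\qquad\btot(H^{ml})=\btot(H^m).
\end{equation}
\end{lemma}

\begin{proof}
For a Hamiltonian $K$, let $\mathcal S(K)\subset\R^2$ be the set of values of $(\A,\Delta)$ on its capped $1$-periodic orbits. Let $L$ generate $\phi$. Both $L\circ\psi^{-1}$ and $L^l$ generate $\phi^l$. By (S3), (S4) and the observation following them, there is a pair $(a,b)\in\R\times\Z$ such that for all $m$ and $j$
$$\mathcal S(L^{ml})=\mathcal S(L^m)+m(a,2b),\qquad c_{j+mb}(L^{ml})=c_j(L^m)+ma.$$
Adding a constant $t$ to $L$ adds $(l-1)t$ to $a$ and leaves $b$ unchanged. So we may assume that $a=2b$.

Let $H=L^N$. For $H^m$ the translation is by $mb\cdot(2N,2N)$, which is a recapping. Hence $\mathcal S(H^{ml})=\mathcal S(H^m)$ and $c_j(H^{ml})=c_j(H^m)$. The equality of total bar lengths follows from (B1).

The set of values of $\A-\Delta$ on $\mathcal S(H^m)$ is bounded, because the augmented action is continuous on the compact fixed set. It is also closed under multiplication by $l$, because iterating orbits gives
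$$l\cdot\mathcal S(H^m)\subset\mathcal S(H^{ml})=\mathcal S(H^m).$$
So it equals $\{0\}$, and $H$ is diagonal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $l$ is negative, replace $(\psi,l)$ by $(\psi^2,l^2)$. It then suffices to show, for $l\ge2$, that $\phi^{NR}=\mathrm{id}$, where
$$R=N!\,(l^{N!}-1).$$
Write $l=pk$ with $p$ prime, and use coefficients in $\mathbb F_p$. Let $H$ be given by Lemma \ref{lemma:normalise}, and put $G_i=H^{k^i}$. Applying Theorem \ref{thm:finite} $i$ times, and then \eqref{eq:invariance}, we obtain for each $m$
$$p^i\,\btot(G_i^m)\le\btot(H^{ml^i})=\btot(H^m)<\infty.$$
So $\btot(G_i^m)\to0$. Pass to a subsequence as in Lemma \ref{lemma:linear}, with limit measures $\sigma_m$.

By \eqref{eq:invariance} we have $\sigma_{l\cdot N!}=\sigma_{N!}$, so Lemma \ref{lemma:linear} gives $l_*\sigma_{N!}=\sigma_{N!}$. Thus multiplication by $l$ maps the support of $\sigma_{N!}$ onto itself. The support has at most $N$ points, so this map is a permutation whose order divides $N!$. Every point $t$ of the support therefore satisfies $(l^{N!}-1)t=0$ in $\T$. Using Lemma \ref{lemma:linear} again,
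$$\sigma_R=(l^{N!}-1)_*\sigma_{N!}=N\delta_0.$$
In other words, the distance from each $c_j(G_i^R)$ to $2N\Z$ tends to zero.

The Hamiltonians $G_i^R$ and $\overline{G_i^R}$ are diagonal. By Lemma \ref{lemma:small}(1) and (S1), the two numbers
$$c_0(G_i^R)\quad\text{and}\quad c_0\big(\overline{G_i^R}\big)=-c_{-n}(G_i^R)$$
lie in $[0,2n]$. Since $2n<2N$, the only point of $2N\Z$ in this interval is $0$. So both numbers tend to zero.

We also have $\beta_1(G_i^{Rl})\le\btot(G_i^{Rl})\to0$, and the same for the inverse by (B1). Hence, for some large $i$, Lemma \ref{lemma:small}(2) applies to both $G=G_i^R$ and $\overline G$. Combining it with \eqref{eq:invariance} and (S1),
$$l\,c_0(G)=c_0(G^l)=c_0(G),\qquad l\,c_0(\overline G)=c_0(\overline G^{\,l})=c_0(\overline G).$$
So $c_0(G)=c_0(\overline G)=0$. By (S2), $\phi^{NRk^i}=\phi_G=\mathrm{id}$.

Thus $\phi$ has finite order. As $\phi$ and $\phi^l$ are conjugate they have the same order, which is therefore prime to $l$, and so to $k$. It follows that the order divides $NR$.
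\end{proof}

\section{Applications to group actions}\label{sec:applications}

\subsection{$S$-arithmetic groups}

\begin{corollary}\label{cor:arithmetic}
Let $\mathbf G$ be a simply connected, absolutely almost simple, isotropic algebraic group over a number field $F$ with ring of integers $\mathcal O$. Let $s\ge2$, and let $\Gamma\subset\mathbf G(F)$ be commensurable with $\mathbf G(\mathcal O[1/s])$. For each $n$ there is a subgroup of finite index in $\Gamma$ that lies in the kernel of every homomorphism $\Gamma\to\Ham(\CP^n)$.
\end{corollary}

\begin{proof}
As $\mathbf G$ is isotropic, $\mathbf G(F)$ contains a nontrivial unipotent element. The Jacobson--Morozov theorem then gives an $F$-morphism $\SL_2\to\mathbf G$ with finite kernel. A subgroup of finite index in $\SL_2(\Z[1/s])$ is mapped into $\Gamma$. For some integers $a,b\ge1$ this subgroup contains the matrices
$$\begin{pmatrix}1&a\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}s^b&0\\0&s^{-b}\end{pmatrix}.$$
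Their images $u,g\in\Gamma$ satisfy $gug^{-1}=u^{l}$ with $l=s^{2b}$, and $u$ has infinite order. By Theorem \ref{thm:main}, there is an $r\ge1$ such that every homomorphism to $\Ham(\CP^n)$ kills $u^r$.

The group $\mathbf G$ has positive rank at each archimedean place and at each place dividing $s$, so the sum of these ranks is at least two. In this situation Margulis' normal subgroup theorem \cite[Chapter VIII]{margulis} says that a normal subgroup of $\Gamma$ is either finite or of finite index. The normal closure of $u^r$ is infinite, so it has finite index.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The generator $a$ has infinite order in $BS(1,l)$, and its image has finite order by Theorem \ref{thm:main}. This gives (1). Part (2) is Corollary \ref{cor:arithmetic} for $\SL_d$ over $\mathbb Q$.
\end{proof}

\subsection{Examples}

\begin{exmpl}
Higman's group \cite{higman} has generators $a_i$, for $i\in\Z/4$, and relations $a_ia_{i+1}a_i^{-1}=a_{i+1}^2$. Every homomorphism from it to $\Ham(\CP^n)$ is trivial. Indeed, the image of $a_i$ has finite order $r_i$ by Theorem \ref{thm:main}, and $r_{i+1}$ divides $2^{r_i}-1$. We conclude as Higman does. Suppose that $q$ is the least prime dividing any of these orders, say $q\mid r_{i+1}$. The order of $2$ modulo $q$ exceeds $1$, and divides both $r_i$ and $q-1$. So $r_i$ has a prime factor less than $q$, which is a contradiction.
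\end{exmpl}

\begin{exmpl}
Let $l\ge2$, and let $\zeta$ be a primitive root of unity of order $l^N-1$. The matrix $\operatorname{diag}(\zeta,\zeta^l,\dots,\zeta^{l^n})$ is conjugate to its $l$-th power by a cyclic permutation of the coordinates. It acts on $\CP^n$ with order $(l^N-1)/(l-1)$. So the bound on the order in Theorem \ref{thm:main} has to depend on both $n$ and $l$.
\end{exmpl}

\begin{exmpl}
The maps $z\mapsto z+(1,0,\dots,0)$ and $z\mapsto lz$ of $\C^n$ extend to a faithful holomorphic action of $BS(1,l)$ on $\CP^n$. So Theorem \ref{thm:main} fails for diffeomorphisms that are merely isotopic to the identity.
\end{exmpl}

\begin{rmk}\label{rmk:limits}
The relation $\psi\phi\psi^{-1}=\phi^l$ bounds $\btot$ along the iterates $\phi^{l^i}$, and this is what starts the proof. We do not know such a bound for a unipotent element of $\SL_3(\Z)$, or for the generator $a$ of $BS(2,3)$, so we cannot treat these groups. The proof is also specific to $\CP^n$. In particular, it uses that the minimal Chern number exceeds $n$, in order to pass from $c_0$ being close to $2N\Z$ to $c_0$ being close to zero.
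\end{rmk}

\end{document}
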